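\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\bbr{{\mathbb R}}
\def\bbc{{\mathbb C}}
\def\bbh{{\mathbb H}}
\def\bbk{{\mathbb K}}
\def\bbz{{\mathbb Z}}
\def\eps{\varepsilon}
\def\Ric{\operatorname{Ric}}
\def\KO{\widetilde{KO}}
\def\KSp{\widetilde{KSp}}

\begin{document}

\title{On Ricci Positivity for Highly Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Crowley and Wraith proved that for odd $n\geq 3$ every closed $(n-1)$-connected, $n$-parallelizable manifold of dimension $2n+1$ carries a metric of positive Ricci curvature after connected sum with a homotopy sphere. For even $n$ they needed the homology to be torsion free. We remove this restriction for all even $n\geq 4$. No homotopy sphere is needed when the manifold bounds a parallelizable one. In particular, the link of every isolated complete intersection singularity of complex dimension at least four has a metric of positive Ricci curvature. So does every closed $5$-connected $13$-manifold. The metrics are lifted from the quotient of a semifree action of $S^1$ or $S^3$.
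\end{abstract}

\maketitle

\section{Introduction}

This note concerns metrics of positive Ricci curvature on closed $(n-1)$-connected manifolds $M$ of dimension $2n+1$. Such a manifold is {\it $n$-parallelizable} if its tangent bundle is trivial over the $n$-skeleton, which is automatic for $n\equiv 3,5,6,7 \bmod 8$. Wraith \cite{Wra97} found Ricci positive metrics on the homotopy spheres that bound parallelizable manifolds, and Boyer and Galicki \cite{BG06} found many Sasakian examples among links of singularities. Crowley and Wraith \cite{CW17} then proved that for odd $n\geq 3$ every $n$-parallelizable $M$ has such a metric after connected sum with a suitable homotopy sphere. For even $n$ their plumbings along trees only produce manifolds with torsion free homology. To our knowledge the case with torsion has remained open apart from special families. The best general results give weaker curvature conditions, namely $2$-positive Ricci curvature \cite{CW22} and positive Bakry--\'Emery Ricci curvature \cite{RT24}.

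We settle this case for all even $n\geq 4$ (Theorem \ref{main}). The homotopy sphere cannot be omitted in general, since some homotopy spheres of dimension $8j+1$ do not even admit positive scalar curvature \cite{Hit74}. It can be omitted for links of isolated complete intersection singularities (Corollary \ref{links}) and in dimension $13$ (Proposition \ref{thirteen}).

Our construction loosely resembles the type changing of Boyer and T{\o}nnesen-Friedman \cite{BT18}. They showed that positivity belongs to the Reeb field and not to the underlying CR manifold. On a join with $S^3$ one can trade a circle action with indefinite quotient for one with positive quotient, and then obtain positive Ricci curvature by shrinking the orbits. A negative Sasakian link has a one dimensional Sasaki cone, so no such trade is possible there. We work in the smooth category, and allow the action to have fixed points. The action is built from the topological join of a classical link with Hopf fibers, and the quotient is a standard sphere. The explicit metrics which we use near the fixed points are given in Appendix \ref{app}.

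\section{The Orbit Manifold}\label{orbit}

Throughout, $\bbk$ is $\bbc$ or $\bbh$, $G$ is its group of unit scalars, and $q=\dim G\in\{1,3\}$. The group $G$ acts on $\bbk$ and $\bbk^2$ by scalars from the right. We call a smooth $G$-action on a manifold $M$ a {\it Hopf action} if its fixed set $F$ is non-empty and everywhere of codimension $2q+2$, and the action is free on $M\setminus F$.

An invariant tubular neighborhood of $F$ then has the form $P\times_\Gamma\bbk^2$, where $P\to F$ is a principal bundle with group $\Gamma=U(2)$ or $Sp(2)$. The norm preserving cone on the Hopf map $S^{2q+1}\to S^{q+1}$ identifies its quotient with the vector bundle $P\times_\Gamma\bbr^{q+2}$. This makes $B=M/G$ a smooth manifold containing $F$ as a submanifold. We call $B$ the {\it orbit manifold}, and write $r$ for the fiber radius in both tubes.

\begin{example}
Let $Q(w)$ be a weighted homogeneous polynomial in at least two variables with an isolated singularity. On the link of $z_0z_1=Q(w)$, the action $(z_0,z_1,w)\mapsto(e^{it}z_0,e^{-it}z_1,w)$ is a Hopf action whose fixed set is the link of $Q$. Its generator preserves the Sasakian structure, but it has zeros and so lies outside the Sasaki cone.
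\end{example}

\begin{theorem}\label{lift}
Let $M$ be a closed connected manifold with a Hopf action whose fixed set has positive dimension. If the orbit manifold $B$ admits a metric of positive Ricci curvature, then $M$ admits a $G$-invariant metric of positive Ricci curvature.
\end{theorem}

\begin{remark}
Nothing is assumed about the geometry of $F$. Free actions are treated in \cite{Nas79,GPT98}, and isolated singular orbits in \cite{And90,BSW13,Wra14}; the use of gravitational instantons for this purpose goes back to Anderson \cite{And90}. Searle and Wilhelm \cite{SW15} lift positive Ricci curvature from an orbital distance metric when the principal orbits have finite fundamental group. An orbital distance metric has a cone singularity along $F$, whereas we start from any smooth metric on $B$.
\end{remark}

Fix a connection on $P$ and a metric $g_F$ on $F$, and put $\ell=\dim F\geq 1$. Let $g_S$ be the unit round metric of $S^{q+1}$ and $\theta_0$ the Hopf connection, so that the Euclidean metric of $\bbk^2$ is $dr^2+\frac14r^2g_S+r^2|\theta_0|^2$. For functions $h,f$ put $h_\eps(r)=\eps h(r/\eps)$ and $f_\eps(r)=\eps f(r/\eps)$. Declaring the horizontal spaces of $P$ orthogonal to the fibers, we define on the two tubes
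\begin{align*}
\bar g_\Lambda&=e^{-2\Lambda r^2}g_F+dr^2+r^2g_S,\\
g_{\Lambda,\eps}&=e^{-2\Lambda r^2}g_F+dr^2+h_\eps^2\,g_S+f_\eps^2\,|\theta_0|^2 .
\end{align*}
The next result is proved in Appendix \ref{app}.

\begin{proposition}\label{tube}
The functions $h,f$ can be chosen so that $g_{\Lambda,\eps}$ is smooth and the following hold.
\begin{enumerate}
\item As $\eps\to0$, $h_\eps\to r$ and $f_\eps/\eps\to f_\infty$ for a constant $f_\infty>0$. If $q=1$, then also $\eps^{-1}\log(f_\eps/\eps)\to-1/(4r)$. The convergence is in $C^2$ on compact subsets of $(0,\infty)$.
\item There are $\Lambda,R>0$ such that $\bar g_\Lambda$ and all $g_{\Lambda,\eps}$ with $0<\eps\leq1$ have positive Ricci curvature on $\{r\leq R\}$.
\end{enumerate}
\end{proposition}

We first put the metric of $B$ into a normal form, using a conformal change near a submanifold in the manner of \cite{SW15}. Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Cut-off functions of $r$ are extended by constants outside the tube.

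\begin{lemma}\label{normal}
If $B$ admits a metric of positive Ricci curvature, then it admits one that equals $\bar g_\Lambda$ near $F$, for some $g_F$ and with $\Lambda$ as in Proposition \ref{tube}.
\end{lemma}

\begin{proof}
Let $g$ be Ricci positive and $b=\dim B$. By the uniqueness of tubular neighborhoods we may assume, after pulling $g$ back by a diffeomorphism, that near $F$ our tube is the normal exponential tube of $g$ and $r$ is the distance to $F$. Let $g_F$ be the induced metric and take $\Lambda,R$ from Proposition \ref{tube}. Then $g$ and $\bar g_\Lambda$ agree at the points of $F$. For both of them $\partial_r$ is a unit normal to the level sets of $r$. For small $\delta>0$ put
$$g_\delta=\bar g_\Lambda+\chi(r/2\delta)\,(g-\bar g_\Lambda).$$
This metric is Ricci positive outside $\{\delta\leq r\leq2\delta\}$. Since $g-\bar g_\Lambda=O(r)$, in fixed charts we have $g_\delta-g=O(r)$, the first derivatives of $g_\delta$ are bounded, and its second derivatives are $O(1/\delta)$. As $F$ has codimension at least $3$, the metric $g_\delta$ therefore satisfies
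$$\Ric\geq-C/\delta,\qquad |dr|=1,\qquad \nabla^2r\geq-C,\qquad \Delta r\geq 2/r-C$$
on a fixed punctured tube, with $C$ independent of $\delta$.

Put $\sigma=1/(2b)$ and fix $r_1<1$ such that $bCr_1<\frac14$ and $\{0<r\leq 2r_1\}$ lies in this tube. For $2\delta<r_1$ define $\psi(r)$ by
$$\psi(0)=0,\qquad \psi'=r^{-\sigma}\chi(r/\delta)\bigl(1-\chi(r/2r_1)\bigr).$$
For $\eta>0$ the conformal change formula gives
$$\Ric(e^{-2\eta\psi}g_\delta)\geq\Ric(g_\delta)+\eta\bigl((b-2)\nabla^2\psi+\Delta\psi\,g_\delta\bigr)-(b-2)\eta^2\psi'^2g_\delta .$$
On $\{r\leq r_1\}$ we have $\psi''\geq-\sigma\psi'/r$ and $0\leq\psi'\leq1/r$. Hence there
$$(b-2)\nabla^2\psi+\Delta\psi\,g_\delta\geq\bigl(2-(b-1)(\sigma+Cr)\bigr)\frac{\psi'}{r}\,g_\delta\geq\frac{5\psi'}{4r}\,g_\delta,$$
and for $\eta\leq1/(4b)$ we obtain
\begin{equation}\label{gain}
\Ric(e^{-2\eta\psi}g_\delta)\geq\Ric(g_\delta)+\eta\frac{\psi'}{r}\,g_\delta .
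\end{equation}
Outside $\{r<r_1\}$ neither $g_\delta$ nor $d\psi$ depends on $\delta$, so we can fix $\eta$, independently of $\delta$, such that the Ricci curvature stays positive there. On $\{\delta\leq r\leq2\delta\}$ we have $\eta\psi'/r\geq\eta(2\delta)^{-1-\sigma}$, which exceeds $C/\delta$ for small $\delta$. By \eqref{gain}, $e^{-2\eta\psi}g_\delta$ is then Ricci positive everywhere. It equals $\bar g_\Lambda$ on $\{r\leq\delta/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
By Lemma \ref{normal} there is a Ricci positive metric $\bar g$ on $B$ which equals $\bar g_\Lambda$ on $\{r\leq2r_0\}$, where $2r_0\leq R$. On the punctured tube in $M$, let $\theta$ be the principal $G$-connection that restricts to $\theta_0$ on the fibers and vanishes on the horizontal spaces of $P$. Extend it from $\{0<r\leq 2r_0\}$ to $M\setminus F$. Put $\chi_0=\chi(2r/r_0)$, and let $\bar g_\eps$ be obtained from $\bar g$ by replacing the coefficient $r^2$ of $g_S$ with $\bigl((1-\chi_0)h_\eps+\chi_0r\bigr)^2$. We consider
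$$g_\eps=\bar g_\eps+\varphi^2|\theta|^2,$$
where $\varphi$ is a positive function on $B\setminus F$ with $\varphi=f_\eps$ on $\{r\leq r_0/4\}$. On that set $g_\eps=g_{\Lambda,\eps}$, so it is smooth and Ricci positive there.

It remains to treat the compact set $B_0=B\setminus\{r<r_0/4\}$, on which $\bar g_\eps\to\bar g$ in $C^2$. Let $U$ be a vertical and $X$ a horizontal unit vector over $B_0$. O'Neill's formulas \cite[9.36]{Bes87} give
\begin{equation}\label{oneill}
\begin{aligned}
\Ric(U,U)&\geq(q-1)\frac{1-|d\varphi|^2}{\varphi^2}-\frac{\Delta\varphi}{\varphi},\\
\Ric(X,X)&\geq\Ric_{\bar g_\eps}(X,X)-q\frac{\nabla^2\varphi(X,X)}{\varphi}-C\varphi^2,\\
|\Ric(X,U)|&\leq C(\varphi+|d\varphi|).
\end{aligned}
\end{equation}
Here derivatives refer to $\bar g_\eps$. The constant $C$ is controlled by the $C^1$ norm of the curvature of $\theta$ on $B_0$, so it is independent of $\eps$.

If $q=3$, take $\varphi=(1-\chi_0)f_\eps+\chi_0\eps f_\infty$. Then $\varphi/\eps\to f_\infty$ in $C^2(B_0)$. The three right hand sides in \eqref{oneill} tend to $+\infty$, $\Ric_{\bar g}(X,X)$ and $0$, so $g_\eps$ is Ricci positive for small $\eps$.

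If $q=1$, we first construct a smooth function $v$ on $B\setminus F$ with $\Delta_{\bar g}v<0$ and $v=-1/(4r)$ on $\{r\leq r_0/2\}$. The function $v_0=-1/(4r)$ satisfies
$$\Delta_{\bar g}v_0=v_0''+(2/r-2\ell\Lambda r)v_0'=-\ell\Lambda/(2r)<0$$
on $\{0<r\leq2r_0\}$. On $B\setminus\{r<r_0\}$ solve $\Delta_{\bar g}v_1=-\kappa$ with boundary value $-1/(4r_0)$. For small $\kappa>0$ we have $\partial_rv_1<\partial_rv_0$ along $\{r=r_0\}$. Extend $v_1$ smoothly across this hypersurface. Near it, the function that equals $v_0$ inside and $v_1$ outside is $\min(v_0,v_1)$. There we replace the minimum by a regularized minimum, which is concave and has non-negative partial derivatives with sum $1$. This gives $v$.

Now take $\varphi=\eps e^{\eps v_\eps}$ with $v_\eps=(1-\chi_0)\eps^{-1}\log(f_\eps/\eps)+\chi_0v$. Then $v_\eps\to v$ in $C^2(B_0)$. By \eqref{oneill} there is $c>0$ such that, for small $\eps$,
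$$\Ric(U,U)\geq c\eps,\qquad\Ric(X,X)\geq c,\qquad\Ric(X,U)=O(\eps).$$
The square of the mixed term is $O(\eps^2)$, so the Ricci tensor is positive definite for small $\eps$.
\end{proof}

\section{The Join Construction}\label{join}

By a {\it handlebody} we mean a manifold $V$ obtained from $D^{2m}$, $m\geq4$, by attaching $m$-handles. We write $\lambda$ for the intersection form on $H_m(V,\bbz)$. Each class $x$ is represented by an embedded sphere, whose normal bundle defines $\alpha(x)\in\pi_{m-1}(SO(m))$.

\begin{theorem}[\cite{Sma62,Wal62a}]\label{wall}
Let $m\geq 4$.
\begin{enumerate}
\item A compact $(m-1)$-connected $2m$-manifold with non-empty $(m-2)$-connected boundary is a handlebody.
\item Two handlebodies are diffeomorphic if they have homology bases $x_1,\dots,x_s$ with the same $\lambda(x_i,x_j)$ for $i<j$ and the same $\alpha(x_i)$.
\end{enumerate}
\end{theorem}

We shall realize these data equivariantly. For parallelizable $V$ this is a form of the periodicity of knots under products with the Hopf link, due to Bredon, Kauffman and Neumann \cite{Bre73,KN77}.

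Put $a=m-q-1$ and $E=\bbr^a\oplus\bbk$, and assume $a\geq2$. We call a class in $\pi_{m-1}(SO(m))$ {\it equivariant} if it is represented by a smooth map $\gamma$ from the unit sphere $S(E)$ to $SO(E)$ which is $G$-equivariant, where $G$ acts on $SO(E)$ by conjugation. Taking pointwise products and inverses shows that the equivariant classes form a subgroup.

\begin{lemma}\label{frame}
Every stably trivial class in $\pi_{m-1}(SO(m))$ is equivariant. If $\bbk=\bbh$ and $m\equiv1,2\bmod8$, then every class is equivariant.
\end{lemma}

\begin{proof}
The stably trivial classes are the multiples of the class of $TS^m$. Up to sign, this class is represented by $x\mapsto R_xR_{x_0}$, where $R_x$ is the reflection in $x^\perp$. This map is equivariant if we take $x_0\in\bbr^a$.

In the second case $\pi_{m-1}(SO)=\bbz_2$, so it suffices to find one equivariant class that is stably non-trivial. Let $S^E=D(E)\cup D(E)$ be the one point compactification of $E$. We construct a real $G$-vector bundle $W$ over $S^E$, with fiber $E$ at the fixed points, whose underlying bundle is stably non-trivial. Such a bundle is equivariantly trivial over each disc, and its clutching function gives the required class.

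Adams \cite[Theorem 1.2]{Ada66} found classes $\mu$ in the stable stems congruent to $1$ or $2$ modulo $8$ that induce non-zero maps in real $K$-theory. These classes desuspend to $S^4$; see \cite{Cur69}.\footnote{In stem $1$ this is the Hopf map. In stem $9$, Toda's class $S^{13}\to S^4$ has order two \cite{Tod62}, so it extends over $Y=S^{13}\cup_2e^{14}$. The extension pulls a generator of $\KO{}^4(S^4)$ back to a generator of $\KO{}^4(Y)=\bbz_4$. Adams' $K$-equivalence $\Sigma^8Y\to Y$ lies in the stable range. Composing with its iterates and restricting to the bottom cell gives the stems $8j+1$. Composing with the Hopf map gives the stems $8j+2$.} Since $a-4\equiv1,2\bmod8$, the pullback of the Hopf bundle by $\mu:S^a\to S^4$ is a right quaternionic line bundle $\xi$ with $[\xi]-[\bbh]\neq0$ in $\KSp(S^a)$.

The fixed set of $S^E$ is $S^a$. The space $S^E$ is obtained from it by attaching one free cell $D^{a+1}\times G$ along the projection $S^a\times G\to S^a$. Let $G$ act on $\xi$ by scalars. As $a\equiv5,6\bmod8$, we have
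\begin{equation}\label{vanish}
\KO(S^a)=\KO(S^{a+1})=0 .
\end{equation}
So the real bundle underlying $\bbr^a\oplus\xi$, which has rank greater than $a$, is trivial. Therefore $\bbr^a\oplus\xi$ extends over the free cell to a $G$-vector bundle $W$.

To identify $W$, let $\bbh_0$ be $\bbh$ with the trivial $G$-action. The left $\bbh$-linear maps $\bbh_0\to\bbh$, $y\mapsto yz$, for $z\in\bbh$, define an equivariant quaternionic Bott class $\beta$. Consider
$$\zeta=([\xi]-[\bbh])\otimes_\bbh\beta\in\KO_G(S^E).$$
By Bott periodicity, $\zeta$ is non-zero after we forget the action. Its restriction to $S^a$ is $([\xi]-[\bbh])\otimes_\bbh([\bbh]-[\bbh_0])$. The term with $\bbh_0$ lies in $\KO(S^a)=0$, so $\zeta$ and $[W]-[E]$ have the same restriction. Restriction is injective, since $\KO_G(S^E/S^a)=\KO(S^{a+1})=0$ by \eqref{vanish}. Thus $[W]-[E]=\zeta$, and $W$ is stably non-trivial.
\end{proof}

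\begin{proposition}\label{action}
Let $V$ be a handlebody of dimension $2m$ with $a=m-q-1\geq2$. Suppose that $V$ is stably parallelizable, or that $\bbk=\bbh$ and $m\equiv1,2\bmod8$. Then $\partial V$ admits a Hopf action of $G$ whose fixed set has dimension $2a-1$ and whose orbit manifold is the standard sphere $S^{2m-q-1}$.
\end{proposition}

\begin{proof}
Fix a basis $x_1,\dots,x_s$ of $H_m(V,\bbz)$. Since $a\geq2$, there is a link of unknotted $(a-1)$-spheres $K_i\subset S^{2a-1}$ with any prescribed linking numbers. Indeed, take each new component to be a connected sum of meridians of the earlier ones, changing self-crossings to unknot it when $a=2$. So there are pairwise transverse neat embeddings $d_i:D^a\to D^{2a}$, with disjoint boundaries $K_i$, whose intersection numbers are $\lambda(x_i,x_j)$ for $i<j$. We may assume that $d_i(x)=|x|\,d_i(x/|x|)$ near the boundary.

Regard $D^{2m}$ as the unit ball of $\bbr^{2a}\oplus\bbk^2$, and choose unit vectors $e_i\in\bbk^2$ spanning distinct lines. Define $\hat d_i:D(E)\to D^{2m}$ by
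$$\hat d_i(x,z)=\bigl(d_i(x),\,c_i(x)\,e_iz\bigr),\qquad c_i(x)^2=\frac{1-|d_i(x)|^2}{1-|x|^2}.$$
The function $c_i$ is smooth and positive, and
$$1-|\hat d_i(x,z)|^2=c_i(x)^2\,(1-|x|^2-|z|^2).$$
So $\hat d_i$ is a neat equivariant embedding. Its boundary $\hat K_i$ is the join of $K_i$ with a Hopf fiber. Two of these discs meet only where $z=0$, that is, at the intersection points of $d_i$ and $d_j$. They meet transversally and with the same signs, because $e_i\bbk\oplus e_j\bbk=\bbk^2$ as oriented spaces and $\bbk$ has even dimension. In particular the spheres $\hat K_i$ are disjoint.

The normal bundle of $\hat d_i$ is equivariantly trivial with fiber $E$, and this frames $\hat K_i$. By Lemma \ref{frame} we can twist this framing equivariantly by $\alpha(x_i)$. Attach equivariant handles $D(E)\times D(E)$ along the resulting framed spheres. By Theorem \ref{wall} the result is diffeomorphic to $V$. The ball and the handles are all modelled on $\bbr^{2a}\oplus\bbk^2$, so we have Hopf actions on $V$ and on $\partial V$.

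The smooth manifold $V/G$ is obtained from $D^{2m}/G$ by attaching copies of $(D(E)\times D(E))/G$ along $(S(E)\times D(E))/G$. The first two spaces are cones, and the third deformation retracts onto $S(E)/G=D^a$. Hence $V/G$ is contractible. Its boundary $\partial V/G$ is simply connected, because $\partial V$ is simply connected and $G$ is connected. Since $\dim V/G\geq 7$, the $h$-cobordism theorem \cite{Sma62} shows that $V/G$ is diffeomorphic to a disc.
\end{proof}

\section{Positivity on Highly Connected Manifolds}

\subsection{Boundaries of Handlebodies}
We now combine the two preceding sections.

\begin{theorem}\label{handle}
Let $V$ be a handlebody of dimension $2m\geq8$. If $4$ divides $m$, assume that $V$ is stably parallelizable. Then $\partial V$ admits a metric of positive Ricci curvature.
\end{theorem}

\begin{proof}
If $m\equiv1,2\bmod8$, then $m\geq 9$ and we take $\bbk=\bbh$. Otherwise we take $\bbk=\bbc$. In that case $V$ is stably parallelizable, either by assumption or because $\pi_{m-1}(SO)=0$. Proposition \ref{action} gives a Hopf action on $\partial V$ whose orbit manifold carries a round metric, and Theorem \ref{lift} applies.
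\end{proof}

\begin{theorem}\label{main}
Let $M$ be a closed $(n-1)$-connected, $n$-parallelizable manifold of dimension $2n+1\geq7$. Then there is a homotopy sphere $\Sigma$ such that $M\#\Sigma$ admits a metric of positive Ricci curvature.
\end{theorem}

\begin{proof}
For odd $n$ this is the main theorem of \cite{CW17}, so let $n$ be even. By Wall \cite{Wal62b} (see also \cite{KM63}), an $(n-1)$-connected, $n$-parallelizable closed $(2n+1)$-manifold can be turned into a homotopy sphere by finitely many surgeries on $n$-spheres. Call this homotopy sphere $-\Sigma$. The inverse surgeries are also on $n$-spheres. They can be performed simultaneously and away from a disc. Hence $M\#\Sigma$ arises from $(-\Sigma)\#\Sigma=S^{2n+1}$ by surgery on a framed link of $n$-spheres. In other words, it bounds a handlebody with $m=n+1$. Since $m$ is odd, Theorem \ref{handle} applies.
\end{proof}

\begin{corollary}\label{links}
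The following manifolds admit metrics of positive Ricci curvature:
\begin{enumerate}
\item every closed $(n-1)$-connected manifold of dimension $2n+1\geq7$ that bounds a parallelizable manifold;
\item the link of every isolated complete intersection singularity of complex dimension at least $4$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), framed surgery below the middle dimension makes the parallelizable filling $n$-connected \cite{KM63}. It is then a stably parallelizable handlebody by Theorem \ref{wall}, and Theorem \ref{handle} applies. The link of an isolated complete intersection singularity of complex dimension $n+1$ is $(n-1)$-connected and bounds its Milnor fiber, which is parallelizable \cite{Ham71}. So (2) follows from (1).
\end{proof}

\begin{remark}
The construction does not reach $n=2$. There $a=1$, and $0$-spheres in a circle can only have linking numbers $0$ and $\pm1$. We also make no claim about manifolds that are not $n$-parallelizable.
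\end{remark}

\subsection{Examples}
The first example uses the circle, and the other two use $S^3$.

\begin{example}
Let $m\geq4$ and consider the Brieskorn link of $z_0^{a_0}+\dots+z_m^{a_m}$. Its natural Sasakian structure is positive exactly when $\sum1/a_i>1$. Otherwise it is null or negative, so its Sasaki cone is a ray and the type cannot change \cite{BT18}. By Corollary \ref{links} the link has a Riemannian metric of positive Ricci curvature for all exponents.
\end{example}

\begin{example}
Let $m=9$, and let $V$ have rank two with $\lambda(x_1,x_2)=2j\neq0$ and $\alpha(x_1)$ stably non-trivial. Then $\partial V$ is a $7$-connected rational homology $17$-sphere with $H_8=\bbz_{2j}\oplus\bbz_{2j}$. Since $\lambda$ vanishes modulo $2$, the obstruction in $H^9(V,\pi_8(SO))$ to a stable framing restricts non-trivially to $\partial V$. So $\partial V$ is not stably parallelizable, and it is not the link of a complete intersection. It is Ricci positive by Theorem \ref{handle}.
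\end{example}

Theorem \ref{lift} also allows exotic orbit manifolds. In dimension $13$ this removes the homotopy sphere.

\begin{proposition}\label{thirteen}
Every closed $5$-connected $13$-manifold admits a metric of positive Ricci curvature.
\end{proposition}

\begin{proof}
Since $\pi_5(SO)=0$, the proof of Theorem \ref{main} writes the manifold as $\partial V\#\Sigma$, with $m=7$ and $\Sigma\in\Theta_{13}\cong\bbz_3$. Since $\pi_6(SO)=0$, Proposition \ref{action} gives a Hopf action of $S^3$ on $\partial V$ with orbit manifold $S^{10}$.

Choose a tube $D^{10}\times S^3$ of free orbits inside a linear ball about a fixed point. Remove it and reglue it by a diffeomorphism of $S^9$ that represents $\Sigma'\in\Theta_{10}$. This gives a Hopf action on $\partial V\#\Sigma''$ with orbit manifold $\Sigma'$. The framed central orbit is a fiber of the Hopf map, so it represents a generator $\nu$ of the stable $3$-stem, and $\Sigma''$ is the value of Bredon's pairing on $(\Sigma',\nu)$. This pairing corresponds to composition in the cokernel of $J$ \cite{Bre67}. Composition with $\nu$ maps the $3$-torsion of the $10$-stem onto the $13$-stem \cite{Tod62}, which is $\Theta_{13}$. So we can arrange that $\Sigma''=\Sigma$ with $3\Sigma'=0$. The homotopy $10$-spheres of order dividing $3$ are Ricci positive \cite{CS20}, and Theorem \ref{lift} finishes the proof.
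\end{proof}

\appendix
\section{Explicit metrics near the fixed set}\label{app}

Here we prove Proposition \ref{tube}. Section \ref{prelim} records the curvature formulas, Section \ref{models} constructs metrics on $\bbk^2$, and Section \ref{tubes} uses them as fibers over $F$.

\subsection{Preliminaries}\label{prelim}
Consider on $\bbk^2$, with radius $t$, the metric
$$k=dt^2+h(t)^2g_S+f(t)^2|\theta_0|^2 .$$
It is invariant under $\Gamma$ and $G$. It is smooth at the origin if $h$ and $f$ are smooth odd functions with $h'(0)=\frac12$ and $f'(0)=1$. By \cite[9.70]{Bes87} and the Gauss and Riccati equations, its Ricci tensor has the following eigenvalues in the radial, horizontal and orbit directions:
\begin{equation}\label{ric}
\begin{aligned}
R_t&=-(q+1)\frac{h''}{h}-q\frac{f''}{f},\\
R_h&=q\frac{1-h'^2}{h^2}-\frac{qf^2}{8h^4}-\frac{h''}{h}-q\frac{h'f'}{hf},\\
R_f&=(q-1)\frac{1-f'^2}{f^2}+\frac{(q+1)f^2}{16h^4}-\frac{f''}{f}-(q+1)\frac{h'f'}{hf}.
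\end{aligned}
\end{equation}
The slope of $h$ has to grow from $\frac12$ to $1$. This contributes negatively to $R_t$, and the concavity of $f$ must compensate.

\subsection{Explicit Metrics of Non-negative Ricci Curvature}\label{models}
For $q=1$ we use the Taub--NUT metric. For $q=3$ we open the cone slowly against a warping function, a device found in \cite{SY91,HNW25,RT24}.

\begin{lemma}\label{model}
There are $h,f$ such that $k$ is smooth, $\Ric_k\geq0$, item (1) of Proposition \ref{tube} holds, and for some $c>0$
\begin{equation}\label{bounds}
h\leq t,\qquad f\leq f_\infty,\qquad \frac{th'}{h}\geq1,\qquad\frac{tf'}{f}\geq\frac{c}{1+t}.
\end{equation}
\end{lemma}

\begin{proof}
For $q=1$ define
$$f'=(1-f^2)^2,\qquad f(0)=0,\qquad h=\frac{f}{2(1-f^2)}.$$
Then $f$ increases to $f_\infty=1$, $h'=\frac12(1+f^2)$ increases to $1$, and $f'=f^2/(4h^2)$. Substitution in \eqref{ric} gives $\Ric_k=0$. The bounds \eqref{bounds} follow from the convexity of $h$ and from $tf'/f\geq f/(4t)$. As $t\to\infty$ we have $f'=O(t^{-2})$, $f''=O(t^{-3})$ and $h''=O(t^{-2})$, which gives the limits of $h_\eps$ and $f_\eps/\eps$. The third limit follows from $\log f\sim-1/(4t)$ and
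$$\frac{d}{dr}\Bigl(\eps^{-1}\log\frac{f_\eps}{\eps}\Bigr)=\frac{f_\eps/\eps}{4h_\eps^2}.$$

For $q=3$ let a dot denote $t\,d/dt$. We prescribe $p=\dot f/f$, and write $s=f^2/t^2$, so that $\dot s=-2(1-p)s$. On $[0,1]$ put $f=t/\sqrt{1+t^2}$; there $p=s=1/(1+t^2)$. Extend $p$ to a smooth non-increasing function with $p=\frac14$ on $[2,T]$, where $T>2$ is so large that $s(T)\leq\frac1{100}$. On $[0,T]$ put $h=t/2$. Then \eqref{ric} becomes
\begin{gather*}
t^2R_t=3(p-p^2-\dot p),\qquad t^2R_h=9-6s-3p,\\
t^2R_f=2/s+4s-3p-3p^2-\dot p .
\end{gather*}
The first two expressions are non-negative. The third equals $2/p+3p-5p^2\geq0$ on $[0,1]$. On $[1,T]$ it is at least $4-\frac94$, because $p,s\leq\frac12$ there.

Now let $\omega$ be a smooth function with $\omega=0$ on $[0,T]$, $\omega=1$ for large $t$, and $0\leq\dot\omega\leq1$. Put $\rho=\frac1{100}$ and define $\phi$ by $\phi(T)=1$ and $\dot\phi=-\rho\omega\phi$. For $t\geq T$ set
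$$p=\phi/4,\qquad h=2^{-\phi}t .$$
Since $s/\phi$ decreases, $s\leq\rho\phi$. The function $w=\dot h/h-1=(\log2)\rho\omega\phi$ satisfies
$$0\leq w\leq\rho\phi,\qquad t^2h''/h=w+w^2+\dot w\leq3\rho\phi .$$
Using $4^\phi\geq1+\phi$ and $\dot p\leq0$, we obtain for $t\geq T$
\begin{align*}
t^2R_t&\geq3p(1-p)-12\rho\phi\geq\bigl(\tfrac9{16}-12\rho\bigr)\phi>0,\\
t^2R_h&\geq3\cdot4^\phi-3(1+w)^2-6s-3\rho\phi-3p(1+w)\geq(2-18\rho)\phi>0,\\
t^2R_f&\geq2/s-2p^2-4p(1+w)>0 .
\end{align*}
For large $t$, the function $\phi$ is a constant multiple of $t^{-\rho}$, and $f=f_\infty e^{-\phi/(4\rho)}$ for a constant $f_\infty$. This gives the limits and the bounds \eqref{bounds}.
\end{proof}

\subsection{Positive Ricci Curvature on the Tubes}\label{tubes}
It remains to prove item (2) of Proposition \ref{tube}. Put $u=e^{-\Lambda r^2}$ with $\Lambda\geq1$, and let $R=(4\ell\Lambda)^{-1/2}$. On $\{r\leq R\}$ we have $e^{-1/4}\leq u\leq1$ and $r\leq1$. The fiber metric $k_\eps$ of $g_{\Lambda,\eps}$ is isometric to $\eps^2k$, so it has non-negative Ricci curvature.

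Each level set of $r$ has two Riemannian submersions with totally geodesic fibers: one onto $(F,u^2g_F)$ \cite[9.59]{Bes87}, and one onto its quotient by $G$. Its shape operator has the constant eigenvalues $u'/u$, $h_\eps'/h_\eps$ and $f_\eps'/f_\eps$. This operator is a constant linear combination of the identity and the two vertical projections, and these are divergence free. By the Codazzi equation, $\partial_r$ is an eigenvector of the Ricci tensor.

For the submersion onto $F$, O'Neill's tensor $A$ and its divergence are given by the curvature of $P$ and its divergence, acting as Killing fields on the fiber. Such a Killing field has a component of size $O(f_\eps)=O(\eps)$ along the $G$-orbits, and a component of size $O(h_\eps)=O(1)$ orthogonal to them.

Write a tangent vector as $X+Z$, with $X$ horizontal over $F$ and $Z$ tangent to $\bbk^2$. Split $Z=Y+U$, with $U$ tangent and $Y$ orthogonal to the $G$-orbit. The Gauss and Riccati equations together with \cite[9.36]{Bes87} give
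\begin{align*}
\Ric(X,X)&\geq\Bigl(-\frac{\Delta u}{u}-(\ell-1)\frac{u'^2}{u^2}-C\Bigr)|X|^2,\\
\Ric(Z,Z)&\geq\Ric_{k_\eps}(Z,Z)-\ell\,\frac{\nabla^2u(Z,Z)}{u},\\
|\Ric(X,Z)|&\leq C|X|\bigl(|Y|+\eps|U|\bigr).
\end{align*}
Here the derivatives of $u$ refer to $k_\eps$, and $C$ is independent of $\Lambda$ and $\eps$. By \eqref{bounds}, the eigenvalues of $-\nabla^2u/u$ satisfy
$$2\Lambda-4\Lambda^2r^2\geq\Lambda,\qquad 2\Lambda\frac{rh_\eps'}{h_\eps}\geq2\Lambda,\qquad2\Lambda\frac{rf_\eps'}{f_\eps}\geq c\Lambda\eps ,$$
with multiplicities $1$, $q+1$ and $q$. In particular
$$-\frac{\Delta u}{u}-(\ell-1)\frac{u'^2}{u^2}\geq6\Lambda-4\ell\Lambda^2r^2\geq5\Lambda.$$
It follows that
$$\Ric(X+Z,X+Z)\geq(5\Lambda-3C)|X|^2+(\Lambda-C)|Y|^2+\eps(c\Lambda-C)|U|^2 .$$
For large $\Lambda$ the right hand side is positive definite. The bound is uniform in $r$, so positivity extends to $r=0$ by continuity.

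The same computation applies to $\bar g_\Lambda$, with the flat fiber $\bbr^{q+2}$ and without the component $U$. This proves Proposition \ref{tube}. \qed

\end{document}
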